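\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\lam}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\nula}{\nu_\lambda}
\newcommand{\Ak}{{\mathcal A}}
\newcommand{\Uk}{{\mathcal U}}
\newcommand{\Dk}{{\mathcal D}}
\newcommand{\Fk}{{\mathcal F}}
\newcommand{\Gk}{{\mathcal G}}
\newcommand{\Tk}{{\mathcal T}}
\newcommand{\Leb}{{\mathcal L}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\freq}{freq}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $\nula^p$ be the Bernoulli convolution with contraction ratio $\lam$ and bias $p$. We determine its dimension spectrum for almost every $\lam\in(\frac12,1)$, for all $p$ and all values of the local dimension.

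In the unbiased case the local dimension exists at every point of the support and takes exactly two values. In the biased case the lower bounds of Jordan, Shmerkin and Solomyak, suitably extended, are equalities; in particular, the multifractal formalism fails throughout the interval left open by Barral and Feng. The set of parameters for which our formula fails has Hausdorff dimension one.
\end{abstract}

\title[The spectrum of typical Bernoulli convolutions]{The multifractal spectrum of typical Bernoulli convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Background}

For a measure $\mu$ on $\R$, let $\underline d(\mu,x)$ and $\ov d(\mu,x)$ be the lower and upper limits of $\log\mu(B(x,r))/\log r$ as $r\searrow0$. When they agree, their common value is the \textit{local dimension} $d(\mu,x)$. The \textit{dimension spectrum} of $\mu$ is
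\[
f_\mu(\alpha)=\dim_H\Delta_\mu(\alpha),\qquad \Delta_\mu(\alpha)=\{x:d(\mu,x)=\alpha\},
\]
with the convention $\dim_H\varnothing=0$. The \textit{multifractal formalism} predicts that $f_\mu$ is the Legendre transform of the $L^q$-spectrum $\tau_\mu$.

For self-similar measures the prediction is correct under the open set condition \cite{CM,AP}. In the presence of overlaps, the results of Feng \cite{Feng07}, Hochman \cite{Hochman}, Shmerkin \cite{Sh19} and Barral and Feng \cite{BF} give most of the increasing part of the spectrum, assuming exponential separation. Far less is known about the remaining part, which requires lower bounds for the measure at exceptional points. B\'ar\'any, Simon and \'Spiewak \cite{BSS} obtained the full spectrum for a class of self-similar measures with typical translations, but transversality in the translations is not available for the measures studied here.

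\subsection{Bernoulli convolutions}

Let $\lam\in(\frac12,1)$ and, without loss of generality, $p\in(0,\frac12]$. The Bernoulli convolution $\nula^p$ is the image of $(p,1-p)^\N$ under
\[
\Pi_\lam:\{0,1\}^\N\to I_\lam=\Bigl[0,\frac\lam{1-\lam}\Bigr],\qquad \Pi_\lam(\om)=\sum_{n\ge1}\om_n\lam^n.
\]
We write $f_{\lam,p}$ for its dimension spectrum, and $\nula=\nula^{1/2}$. The elements of $\Pi_\lam^{-1}(x)$ are the \textit{expansions} of $x$. Let $\Ak_\lam$ be the set of points with only one expansion, and let $\Uk_\lam=\Pi_\lam^{-1}(\Ak_\lam)$. For $\lam>g=\frac{\sqrt5-1}2$ the set $\Ak_\lam$ consists of the endpoints of $I_\lam$ \cite{EJK}. It has positive dimension exactly when $\lam^{-1}$ exceeds the Komornik--Loreti constant $1.787\ldots$ \cite{GS}. Put $\chi=-\log\lam$, $s(\lam)=\log2/\chi$, and, for $q\in[0,1]$,
\[
h(q)=-q\log q-(1-q)\log(1-q),\qquad \alpha(q)=\frac{q\log p+(1-q)\log(1-p)}{\log\lam}.
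\]
Let $\alpha_*=1$ if $h(p)\ge\chi$. Otherwise let $\alpha_*=\alpha(q_*)$, where $q_*\in(p,\frac12)$ solves $h(q_*)=\chi$.

Jordan, Shmerkin and Solomyak \cite{JSS} found two sources of exceptional local dimensions. First, the local dimension is $\alpha(q)$ at suitable points of $\Ak_\lam$ whose expansion has frequency of zeros $\freq_0$ equal to $q$. Second, for fixed $p<\frac12$ and almost every $\lam<0.668$, one has $f_{\lam,p}(\alpha(q))\ge h(q)/\chi$ for almost every $q$ with $\alpha(q)<1$. Subsequent work gives the following, where $\tau_0(t)=\log(p^t+(1-p)^t)/\log\lam$.

\begin{theorem}\label{thm:known}{\em(\cite{Feng07,Hochman,Sh19,BF}; see \cite[\S1]{BF})}
For almost every $\lam$ and all $p$:

{\bf (i)} The $L^q$-spectrum of $\nula^p$ equals $\min\{t-1,\tau_0(t)\}$ for $t\ge1$. In particular, $\underline d(\nula^p,x)\ge\min\{1,\alpha(0)\}$ for all $x$.

{\bf (ii)} We have $f_{\lam,p}(\alpha_*)=1$. If $\alpha(q)<\alpha_*$, then $f_{\lam,p}(\alpha(q))=h(q)/\chi$, except possibly when $e^{-h(p)}<\lam<1-p$ and $\tau_0'(t_0)<\alpha(q)<1$. Here $t_0>1$ solves $\tau_0(t_0)=t_0-1$.
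\end{theorem}

This leaves the interval $(\tau_0'(t_0),1)$ and the whole range $\alpha>\alpha_*$. We settle both.

\subsection{Results: the unbiased case}

Let $N_n(x)$ be the number of words of length $n$ that begin an expansion of $x$, and let
\[
E_\lam=\{x\in I_\lam:\ N_n(x)=e^{o(n)}\}\supset\Ak_\lam.
\]

\begin{theorem}\label{thm:unbiased}
For almost every $\lam\in(\frac12,1)$ the set $E_\lam$ is compact, its Hausdorff and box dimensions equal $\dim_H\Ak_\lam<1$, and

{\bf (i)} $d(\nula,x)=s(\lam)$ for all $x\in E_\lam$;

{\bf (ii)} $d(\nula,x)=1$ and $N_n(x)=(2\lam)^{n+o(n)}$ for all $x\in I_\lam\setminus E_\lam$.

\noindent If moreover $\lam>g$, then $E_\lam$ consists of the endpoints of $I_\lam$.
\end{theorem}

\begin{remark}
For $\lam>2^{-1/2}$ the theorem follows from the typical continuity and positivity of the density; see \cite{JSS}. For $\lam>g$, exponential lower bounds on $N_n(x)$ at all interior points were proved in \cite{FS,Baker}. The growth rate at almost every point is studied in \cite{Kempton}.
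\end{remark}

\subsection{Results: the biased case}

\begin{theorem}\label{thm:biased}
For almost every $\lam\in(\frac12,1)$ the following holds for all $p\in(0,\frac12)$ and all $q\in[0,1]$.

{\bf (i)} If $\alpha(q)<\alpha_*$, then $f_{\lam,p}(\alpha(q))=h(q)/\chi$.

{\bf (ii)} We have $f_{\lam,p}(\alpha_*)=1$, and $\ov d(\nula^p,x)\le\alpha_*$ for all $x\in I_\lam\setminus E_\lam$.

{\bf (iii)} If $\alpha(q)>\alpha_*$, then
\begin{equation}\label{eq:large}
f_{\lam,p}(\alpha(q))=\dim_H\Pi_\lam\{\om\in\Uk_\lam:\ \freq_0(\om)=q\}.
\end{equation}
No point of $I_\lam$ has a local dimension outside $[\alpha(0),\alpha(1)]\cup\{\alpha_*\}$.
\end{theorem}

For the parameters in question $\Uk_\lam$ is a shift of finite type, and the right-hand side of \eqref{eq:large} is given by the variational formula \eqref{eq:G} below.

\begin{remark}
On $(\tau_0'(t_0),1)$ the Legendre transform of the $L^q$-spectrum is the affine function $t_0\alpha-t_0+1$. It is tangent at the left endpoint to the strictly concave function in (i). Hence the multifractal formalism fails at every point of this interval.
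\end{remark}

Theorem \ref{thm:known} holds under exponential separation, and so outside a set of parameters of dimension zero. Our last result shows that no such improvement of Theorem \ref{thm:biased} is possible.

\begin{theorem}\label{thm:exceptions}
The set of $\lam\in(\frac12,1)$ for which part {\rm(iii)} of Theorem \ref{thm:biased} fails for some $p$ and $q$ has Hausdorff dimension $1$.
\end{theorem}

To prove Theorem \ref{thm:unbiased} we choose an expansion of $x$ by a Markov chain, a variant of the random $\beta$-transformation \cite{DdV}, which was applied to counting expansions in \cite{Kempton}. A theorem of Jordan and Rapaport shows that the chain has two regimes: it branches at nearly the optimal rate, or not at all. The main difficulty is to prevent a passage from the first regime to the second. We do this by applying Orponen's projection theorem to a tangent set in the $(\lam,x)$-plane. For Theorem \ref{thm:biased} we apply projection estimates successively at many scales, revealing more digits of $\lam$ at each step. The restricted projection theorem of Gan, Guo and Wang lets us do so beyond the interval of transversality.

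\subsection{Notation}

We often omit the subscript $\lam$ from $I_\lam$, $\Pi_\lam$ and $E_\lam$. The letters $c,C$ denote positive constants that may change from line to line, and $o_\delta(1)$ tends to $0$ with $\delta$.

\medskip
\begin{center}
\begin{tabular}{|c|c|}
\hline
Object & Notation\\
\hline
Lebesgue measure; left shift & $\Leb$; $\sigma$\\
Length of $u$; its cylinder; first $n$ digits of $\om$ & $|u|$; $[u]$; $\om|n$\\
Interchange of $0$ and $1$ (reflection) & $\ov u$, $\ov\om$\\
The map $x\mapsto\lam(x+j)$; composition along $u$; its inverse & $S_j$; $S_u$; $T_u$\\
Bernoulli weight of a word; of a set of words & $p_u$; $p(\Omega)$\\
$\{u\in\{0,1\}^n:T_ux\in I\}$; its weight & $W_n(x)$; $M_n(x)$\\
The overlap $S_0I\cap S_1I$ & $C_\lam$\\
The interval $[r,|I|-r]$ & $I[r]$\\
\hline
\end{tabular}
\end{center}
\medskip

Thus $N_n(x)=\#W_n(x)$. The points $T_ux$ with $u\in W_n(x)$, $n\ge0$, are the \textit{descendants} of $x$; for $n=1$ they are its \textit{children}. By self-similarity,
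\begin{equation}\label{eq:ss}
\nula^p(B(x,\lam^nr))=\sum_{|u|=n}p_u\,\nula^p(B(T_ux,r)),\qquad \nula^p(B(x,2|I|\lam^n))\ge M_n(x).
\end{equation}

\section{Proof of Theorem \ref{thm:unbiased}}

\subsection{Results from the literature}\label{subsec:facts}
We use the following facts.

\smallskip
\noindent{\bf (F1)} For almost every $\lam$ the system $\{S_0,S_1\}$ is exponentially separated \cite{Hochman}, and $\nula^q$ is equivalent to $\Leb|_I$ for every $q$ with $h(q)>\chi$ \cite{Sh14,MS}. Until Section \ref{sec:exceptions} we consider only such $\lam$.

\smallskip
\noindent{\bf (F2)} Let $\om$ have an ergodic $\sigma^L$-invariant law $\mu$. Then $\Pi\mu$ is exact dimensional, and
\[
L\chi\dim\Pi\mu=H\bigl(\om|L\,\big|\,\Pi\sigma^L\om\bigr)-H\bigl(\om|L\,\big|\,\Pi\om\bigr)=\min\{L\chi,h_\mu(\sigma^L)\}.
\]
The first equality is \cite[Theorem 2.8]{FH}. The second uses exponential separation and is \cite[Theorem 1.1]{JR}.

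\smallskip
\noindent{\bf (F3)} There is $c>0$ such that, for every series $\psi(t)=1+\sum_{n\ge1}a_nt^n$ with $a_n\in\{-1,0,1\}$ and every $t\in[0,g]$, the inequality $\psi(t)<c$ implies $\psi'(t)<-c$ \cite{PS}. Consequently $\{t\in[0,g]:|\psi(t)|\le r\}$ has diameter at most $Cr$.

\smallskip
\noindent{\bf (F4)} Let $G\subset\R^2$ be nonempty, and let $\dim_A$ denote Assouad dimension. Outside a set of directions of Hausdorff dimension zero, the orthogonal projections of $G$ have Assouad dimension at least $\min\{1,\dim_AG\}$ \cite[Theorem 1.1]{Orponen}.

\subsection{Expansions in base $\lam$}

A point of $I\setminus C_\lam$ has exactly one child. Call $\lam$ \textit{regular} if the successive children of $1$, starting with $1$ itself, reach $C_\lam$, and first do so at an interior point. Otherwise either $\lam$ is algebraic or $1\in\Ak_\lam$, and the latter happens on a null set \cite{EHJ}. So almost every $\lam$ is regular. The next lemma is a form of the familiar fact that $\Uk_\lam$ is typically a locally constant shift of finite type.

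\begin{lemma}\label{lem:safe}
Each regular parameter has a compact interval $J$ as a neighborhood, for which there are $\kappa\in(0,1)$, $\ell_0\in\N$ and a reflection-invariant set of \emph{safe} words of length $\ell_0$ with the following properties. Call $j\ge1$ a \emph{defect} of $\om$ if $\om_j\ldots\om_{j+\ell_0-1}$ is not safe. Then, for all $\lam\in J$:

{\bf (i)} $\dist(S_vI,C_\lam)\ge\kappa$ for every safe word $v$;

{\bf (ii)} if $j$ is a defect of $\om$, then $T_{\ov\om_i}\Pi(\sigma^{i-1}\om)\in I[\kappa]$ for some $j\le i<j+\ell_0$;

{\bf (iii)} $\Uk_\lam$ is the set $\Uk$ of sequences without defects, and its entropy $h_*$ is less than $\chi$.
\end{lemma}

\begin{proof}
If $\kappa$ and $J$ are small, then for all $\lam\in J$ every point within $6\kappa$ of $1$ follows the digits of $1$ for a fixed number of steps, and arrives at a point with both children in $I[\kappa]$. Take $\ell_0$ large, and call $v$ safe if $\dist(S_vI,C_\lam)\ge2\kappa$ at the given regular parameter. After shrinking $J$, (i) holds, and $S_vI$ lies within $3\kappa$ of $C_\lam$ whenever $v$ is not safe.

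In (ii) we may assume that $j=1$ and $\om_1=0$. Let $y=\Pi\om$, so that $T_1y=T_0y-1\le|I|-1$. If $T_1y\ge\kappa$, take $i=1$. Otherwise $T_0y$ is within $6\kappa$ of $1$, and the choice of $\kappa$ applies.

Parts (i) and (ii) give $\Uk_\lam=\Uk$. By (i), two sequences without defects in $[1,k]$ satisfy
\begin{equation}\label{eq:sep}
\om|k\ne\om'|k\ \Longrightarrow\ |\Pi\om-\Pi\om'|\ge\kappa\lam^k.
\end{equation}
Hence $h_*\le-\log\lam$ for all $\lam\in J$, and shrinking $J$ makes this strict.
\end{proof}

Countably many such intervals cover the regular parameters, so we fix one of them, contained in $(\frac12,g)$ or in $(g,1)$. Let $\lam_+=\max J$. By \eqref{eq:sep}, $\Ak_\lam$ is a bi-Lipschitz copy of $\Uk$, so
\begin{equation}\label{eq:dimA}
\dim_H\Ak_\lam=\dim_A\Ak_\lam=h_*/\chi<1.
\end{equation}
Let $Z_m(\delta)$ be the set of sequences with at most $\delta m$ defects in $[1,m]$, and let $K_m(\delta)=\Pi_\lam Z_m(\delta)$, a compact set. Cutting words at their defects shows that, for large $m$,
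\begin{equation}\label{eq:count}
\#\{\om|m:\ \om\in Z_m(\delta)\}\le e^{(h_*+o_\delta(1))m}.
\end{equation}

Theorem \ref{thm:unbiased} rests on two propositions.

\begin{prop}\label{prop:thin}
Suppose $J\subset(\frac12,g)$. For almost every $\lam\in J$ and every $\rho>0$ there are $\delta,C>0$ such that, for each $b\in\N$ and all sufficiently large $m$,
\[
\#\{u\in W_b(x):\ T_ux\in K_m(\delta)\}\le Ce^{\rho b}\quad\text{for all }x\in I.
\]
\end{prop}

\begin{prop}\label{prop:growth}
For almost every $\lam\in J$, all $p\in(0,\frac12]$, all $\e,\delta_0>0$ and all sufficiently large $m$, every $y\in I\setminus K_m(\delta_0)$ satisfies
\begin{equation}\label{eq:growth}
\liminf_{n\to\infty}\frac1n\log M_n(y)\ge-(\alpha_*+\e)\chi.
\end{equation}
If $\lam>g$, this holds for every $y$ in the interior of $I$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:unbiased} (assuming Propositions \ref{prop:thin} and \ref{prop:growth})]
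Suppose first that $\lam<g$. Proposition \ref{prop:growth} with $p=\frac12$ and $\e<s(\lam)-1$ shows that
\begin{equation}\label{eq:EK}
E\subset K_m(\delta)\quad\text{for every $\delta>0$ and all large }m.
\end{equation}
With \eqref{eq:dimA} and \eqref{eq:count}, this gives the dimensions of $E$. The set $E$ contains the endpoints of $I$ and all descendants of its points, so the same is true of its closure. The closure also satisfies \eqref{eq:EK}. Proposition \ref{prop:thin} now shows that $E$ is closed and that
\begin{equation}\label{eq:uniform}
\sup_{x\in E}N_n(x)=e^{o(n)}.
\end{equation}

Let $x\in I\setminus E$. By Proposition \ref{prop:thin} there is $\delta>0$ such that, for arbitrarily large $m$, some descendant of $x$ lies outside $K_m(\delta)$. Since $M_{n+|u|}(x)\ge p_uM_n(T_ux)$, the point $x$ satisfies \eqref{eq:growth} for all $p$ and $\e$. By \eqref{eq:ss},
\begin{equation}\label{eq:offE}
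\ov d(\nula^p,x)\le\alpha_*\quad\text{for all $x\in I\setminus E$ and all }p.
\end{equation}
Part (ii) follows from \eqref{eq:growth}, \eqref{eq:ss} and Theorem \ref{thm:known}(i).

By (F3) and \eqref{eq:count}, the set of $\lam\in J$ with $1\in K_m(\delta)$ has measure at most $Ce^{(h_*+o_\delta(1))m}\lam_+^m$, which is summable for small $\delta$. So for almost every $\lam$ we have $\kappa':=\dist(1,E)>0$. If $y\in E$ and $-\kappa'<T_1y<0$, then $T_0y=T_1y+1$ is a point of $E$ closer than $\kappa'$ to $1$, which is impossible. The other endpoint is symmetric, and the maps $T_j$ do not decrease the distance to $I$. Therefore
\begin{equation}\label{eq:nomiss}
x\in E,\ \ T_ux\notin I\ \Longrightarrow\ \dist(T_ux,I)\ge\kappa'.
\end{equation}
By \eqref{eq:ss},
\begin{equation}\label{eq:onE}
\nula^p(B(x,\kappa'\lam^n))\le M_n(x)\le\nula^p(B(x,2|I|\lam^n))\quad\text{for }x\in E,
\end{equation}
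and (i) follows.

If $\lam>g$, Proposition \ref{prop:growth} shows directly that $E$ consists of the endpoints and that \eqref{eq:offE} and (ii) hold, while \eqref{eq:onE} is immediate.
\end{proof}

\subsection{Proof of Proposition \ref{prop:thin}}

We need a finite version of Furstenberg's construction of microsets \cite{Furstenberg}.

\begin{lemma}\label{lem:tree}
Let $0<\theta'<\theta$, and let $\mu$ be the uniform measure on a set of at least $e^{\theta n}$ words of length $n$ over an alphabet of size $a$. Let $X\subset\{0,\ldots,n-1\}$ contain the last $b$ of these integers, and suppose $\#X\log a<(\theta-\theta')n$. Then there is a word $w$ with $|w|<n$, $|w|\notin X$ and $\mu[w]>0$, such that $\mu[wv]\le e^{-\theta'|v|}\mu[w]$ whenever $|v|\le b$.
\end{lemma}

\begin{proof}
Otherwise, start with the empty word. At a length in $X$ append a most likely letter, and at any other length append a word $v$ violating the inequality. This produces a word of length $n$ and mass at least $a^{-\#X}e^{-\theta'n}>e^{-\theta n}$.
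\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:thin}]
It suffices to treat a fixed $\rho$. Let $\Lambda_m(b_0,\delta)$ be the set of $\lam\in J$ for which some $x$ has more than $e^{\rho b_0}$ words $u\in W_{b_0}(x)$ with $T_ux\in K_m(\delta)$. We claim that there are $b_0,\delta$ such that
\begin{equation}\label{eq:claim}
\Leb(\Lambda_m(b_0,\delta))\le m^{-2}\quad\text{for all large }m.
\end{equation}
This is enough. Indeed, if $|u|=b$, $m\ge2b/\delta$ and $T_ux\in K_m(\delta/2)$, then $T_{u'}x\in K_m(\delta)$ for all prefixes $u'$ of $u$. So Borel--Cantelli and iteration give the proposition, with $\delta/2$ in place of $\delta$ and $C=2^{b_0}$.

Suppose the claim is false, and fix $h_*<\theta'<\theta<-\log\lam_+$. Given $b$, choose successively $b_0$ large, $\delta$ small, and $m$ very large and violating \eqref{eq:claim}. The constants $c,C$ below do not depend on $b$.

\smallskip
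\noindent\textit{Step 1: a tree of expansions.} For each $\lam\in\Lambda_m(b_0,\delta)$ apply Lemma \ref{lem:tree}, with exponents $\rho/2<\rho$, to the corresponding set of words, and replace $x$ by $T_wx$. We obtain a point $x(\lam)$ and a probability measure $\mu$, with support $A\subset\{0,1\}^b$, such that
\begin{equation}\label{eq:frost}
\mu[v]\le e^{-\rho|v|/2}\quad\text{for }|v|\le b.
\end{equation}
Moreover, each $u\in A$ begins an expansion $\om^u(\lam)$ of $x(\lam)$ with at most $\delta m+b_0$ defects in $[1,m]$. By pigeonholing, $\mu$ and the positions of all these defects are constant on a set $\Lambda'$ of parameters of outer measure at least $e^{-o_\delta(1)m}$.

\smallskip
\noindent\textit{Step 2: a good scale.} Regard $(\om^u(\lam)|m)_{u\in A}$ as one word over the alphabet $\{0,1\}^A$. By \eqref{eq:frost}, $A$ contains words with different first digits. Hence, by (F3), the first $n$ letters of this word determine $\lam$ up to $C\lam_+^n$. In particular, at least $e^{\theta m}$ different words arise from $\Lambda'$.

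Apply Lemma \ref{lem:tree} to these words. Let $X$ consist of the last $b$ lengths, the lengths $n<\sqrt m$, and those $n$ for which $(n,n+b]$ contains one of the defects. We obtain $n\ge\sqrt m$ and $\Lambda''\subset\Lambda'$ on which the first $n$ letters are constant, there are no defects in $(n,n+b]$, and the next $k$ letters take at least $e^{\theta'k}$ values, for every $k\le b$.

\smallskip
\noindent\textit{Step 3: linearization.} Fix $\lam_0\in\Lambda''$. For $\lam\in\Lambda''$ we have $|\lam-\lam_0|\le C\lam_+^n$, so $(\lam/\lam_0)^n=1+o(1)$ as $m\to\infty$. A second use of (F3) then gives $|\lam-\lam_0|\le C\lam_0^n$. Let $D_u$ be the derivative of $t\mapsto\Pi_t(\om^u(\lam_0))$ at $\lam_0$, and put
\[
(s,t)=\lam_0^{-n}\bigl(\lam-\lam_0,\ x(\lam)-x(\lam_0)\bigr).
\]
Since $\om^u(\lam)|n=\om^u(\lam_0)|n$, Taylor's formula gives
\begin{equation}\label{eq:lin}
t-D_us=\Pi_{\lam_0}(\sigma^n\om^u(\lam))-\Pi_{\lam_0}(\sigma^n\om^u(\lam_0))+o(1),\qquad u\in A.
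\end{equation}
We take $m$ so large that the error is below $\kappa2^{-b}/4$. Let $G_b$ be the closure of the set of points $(s,t)$ obtained from $\Lambda''$. These sets are uniformly bounded. By \eqref{eq:lin}, \eqref{eq:sep} and Step 2, for each $k\le b$ the set $G_b$ contains at least $e^{\theta'k}$ points which are $c\lam_0^k$-separated.

If $u,u'\in A$ first differ at position $i$, then (F3) gives $|D_u-D_{u'}|\ge c2^{-i}$, because $\om^u(\lam_0)$ and $\om^{u'}(\lam_0)$ expand the same point. By \eqref{eq:frost}, the law of $D_u$ under $\mu$ gives mass at most $e^{-\rho k/2}$ to every interval shorter than $c2^{-k}$, for $k\le b$.

\smallskip
\noindent\textit{Step 4: the limit.} Let $b\to\infty$ along a subsequence for which $\lam_0\to\lam_\infty$, the sets $G_b$ converge to a compact set $G$, and the laws of $D_u$ converge. The limit law has a positive Frostman exponent, so its support has positive Hausdorff dimension. For each $D$ in this support, \eqref{eq:lin} shows that $\{t-Ds:(s,t)\in G\}$ lies in a translate of $\Ak_{\lam_\infty}$. On the other hand,
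\[
\dim_AG\ge\ov{\dim}_BG\ge\frac{\theta'}{|\log\lam_\infty|}>\frac{h_*}{|\log\lam_\infty|}.
\]
By \eqref{eq:dimA}, this contradicts (F4).
\end{proof}

\subsection{Proof of Proposition \ref{prop:growth}}

Fix $\lam\in J$, satisfying Proposition \ref{prop:thin} if $\lam<g$, and fix $p$ and $\e$. Let $\eta=\min\{\kappa,|I|-1\}/6$. Every point of $I[2\eta]$ has a child in $I[2\eta]$, and every point of $I[r]$ has a descendant there after $O(\log(1/r))$ steps. So, for large $L$ and $z\in I[\eta/2]$, the set
\[
W'(z)=\{u\in\{0,1\}^L:\ T_uz\in I[2\eta]\}
\]
is nonempty. Write $M'(z)=p(W'(z))\in[p^L,1]$. Call $z$ \textit{bad} if $\#W'(z)=1$ or $M'(z)<\lam^{(\alpha_*+\e/2)L}$.

\begin{lemma}\label{lem:bad}
The measure of the set of bad points tends to $0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Choose $q$ with $h(q)>\chi$ and $\alpha(q)+1-h(q)/\chi<\alpha_*+\e/2$. Let $f$ be the density of $\nula^q$, which is positive almost everywhere on $I$ by (F1), and let $n=L-\lceil\sqrt L\rceil$. In the identity $f(z)=\lam^{-n}\sum_{|u|=n}q_uf(T_uz)$ keep only the terms for which $f(T_uz)\le n$, $T_uz\in I[1/n]$, and the number of zeros in $u$ is within $n^{2/3}$ of $qn$. The integral of what remains tends to $1$. So the remaining sum converges to $f$ in $L^1$, and exceeds $1/n$ outside a set of measure $o(1)$. Where it does, at least $e^{(h(q)-\chi)n-o(n)}$ words remain. Each has $p_u=\lam^{\alpha(q)n+o(n)}$ and extends to a word of $W'(z)$.
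\end{proof}

Define a Markov chain on $I[\eta]$ as follows. From $y$, choose $z$ uniformly in $[y-\eta\lam^L,y+\eta\lam^L]$, then choose $u\in W'(z)$ with probability $p_u/M'(z)$, and move to $T_uy\in I[\eta]$. The total probability $P(u\mid y)$ of choosing $u$ is continuous in $y$. Let $y=y_0,y_1,\ldots$ be the states and $u_1,u_2,\ldots$ the chosen words. Then $\om=u_1u_2\ldots$ is an expansion of $y$, and we denote its law by $\PP_y$.

Call a $\sigma^L$-invariant measure $\mu$ on $\Pi^{-1}I[\eta]$ \textit{stationary} if $\mu=\int\PP_{\Pi\om}\,d\mu(\om)$. As for any Markov chain, its ergodic components are then stationary. We will use the following observation:
\begin{equation}\label{eq:limits}
\parbox{0.86\textwidth}{if $\mu_n$ is one of the measures $\PP_y$, conditioned on an event of probability $e^{-o(n)}$, then every limit of $\frac1n\sum_{i<n}\sigma^{iL}\mu_n$ is stationary.}
\end{equation}
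Indeed, if $f$ depends on finitely many digits, then $F(\om)=f(\om)-\int f\,d\PP_{\Pi\om}$ is continuous. The sequence $F\circ\sigma^{iL}$ splits into finitely many bounded martingale difference sequences under $\PP_y$. By Azuma's inequality, $F$ has integral zero for every such limit.

On $\Pi^{-1}I[\eta]$ define
\[
\varphi(\om)=\log\frac{p_{\om|L}}{P(\om|L\mid\Pi\om)},\qquad \xi(\om)=1-P(\om|L\mid\Pi\om),\qquad \Xi_n=\sum_{i<n}\xi\circ\sigma^{iL}.
\]
The function $\xi$ is continuous, and $\varphi$ is lower semicontinuous and bounded below. Assume $L\ge\ell_0$. A defect in the block $u_k$ produces, by Lemma \ref{lem:safe}(ii), an alternative digit leading to $I[\kappa]$ in that block or the next. For every possible $z$ at that step, the alternative extends to a word of $W'(z)$, so $\xi\ge p^L$ there. Hence, almost surely,
\begin{equation}\label{eq:defects}
\#\{\text{defects of $\om$ in }[1,nL]\}\le C_L(\Xi_n+1),\qquad C_L=2Lp^{-L}.
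\end{equation}

\begin{lemma}\label{lem:regimes}
If $L$ is large, there is $\rho_0>0$ such that every ergodic stationary measure $\mu$ with $\int\xi\,d\mu>0$ satisfies
\[
\int\varphi\,d\mu\ge-(\alpha_*+\e)L\chi\quad\text{and}\quad H(u_1\mid y_0)\ge\rho_0.
\]
\end{lemma}

\begin{proof}
The Markov property gives $h_\mu(\sigma^L)=H(u_1\mid u_2,u_3,\ldots)=H(u_1\mid y_1)$. Since $\int\xi\,d\mu>0$, we have $H(u_1\mid y_0)>0$. So the minimum in (F2) is $L\chi$. Let $z$ be the auxiliary point used in the first step, and $\mathfrak h(z)$ its differential entropy. By the data processing inequality for mutual information,
\[
L\chi\le H(u_1)-H(u_1\mid y_0)\le\mathfrak h(z)-\log(2\eta\lam^L).
\]
Thus $\mathfrak h(z)\ge\log(2\eta)$. If $z$ is bad with probability $t$, then
\[
\mathfrak h(z)\le\log(2|I|)+t\log\Leb\{\text{bad points}\}.
\]
By Lemma \ref{lem:bad}, $t\to0$ as $L\to\infty$, uniformly in $\mu$. Finally, $H(u_1\mid y_0)\ge H(u_1\mid z)$, which gives $\int\varphi\,d\mu\ge\EE\log M'(z)$. When $z$ is not bad, at least two words have conditional probability at least $p^L$. Both claims follow.
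\end{proof}

Fix such an $L$. The next lemma says that the chain is very unlikely to branch a little and then stop branching.

\begin{lemma}\label{lem:transition}
Suppose $\lam<g$. For every sufficiently small $\delta>0$ there is $c>0$ such that the event
\[
\Tk_n=\{\Xi_n\ge\delta n/2,\ \text{ and }\ \Xi_n-\Xi_k\le2\delta(n-k)\text{ for all }0\le k<n\}
\]
satisfies $\PP_y(\Tk_n)\le e^{-cn}$ for all $y\in I[\eta]$ and all large $n$.
\end{lemma}

\begin{proof}
Let $\delta_1,C$ be given by Proposition \ref{prop:thin} for $\rho=\rho_0/(2L)$, and assume $2C_L\delta<\delta_1L$. By \eqref{eq:defects},
\begin{equation}\label{eq:onT}
y_k\in K_{(n-k)L}(\delta_1)\quad\text{on $\Tk_n$, whenever $n-k$ is large.}
\end{equation}
Suppose that $\PP_y(\Tk_n)=e^{-o(n)}$ along a sequence of pairs $(y,n)$. Conditioning on $\Tk_n$ in \eqref{eq:limits} gives a stationary measure $\mu$ with $\int\xi\,d\mu\ge\delta/2$. By Lemma \ref{lem:regimes}, a positive proportion of its ergodic components satisfy $H(u_1,\ldots,u_b\mid y_0)\ge b\rho_0$ for all $b$. Choose $b$ with $e^{b\rho_0}>Ce^{\rho bL}$. Then there is $\theta>0$ such that the relatively open set
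\[
O=\{y\in I[\eta]:\ \PP_y[v]>\theta\text{ for more than $Ce^{\rho bL}$ words $v$ of length }bL\}
\]
has $\Pi\mu(O)>4\theta$. So, for large $n$ in the subsequence, with conditional probability at least $\theta$ given $\Tk_n$ there are at least $2\theta n$ times $k\le(1-\theta)n$ with $y_k\in O$.

At each such time, by Proposition \ref{prop:thin}, the probability given the past that \eqref{eq:onT} fails at time $k+b$ is at least $\theta$. Using successive visits to $O$ at least $b$ steps apart, we obtain $\theta\,\PP_y(\Tk_n)\le(1-\theta)^{2\theta n/b-1}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
Suppose first that $\lam<g$. A point $y\notin K_m(\delta_0)$ reaches $I[\eta]$ by a forced, possibly empty, run of equal digits, which accounts for at most $\ell_0$ defects. After halving $\delta_0$ we may therefore assume $y\in I[\eta]$. Let $n_1=\lceil m/L\rceil$. If $\delta$ is small in terms of $\delta_0$ and $L$, and $m$ is large, then \eqref{eq:defects} gives $\Xi_{n_1}\ge2\delta n_1$ almost surely. Consider the event
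\[
A=\{\Xi_n>\delta n\text{ for all }n\ge n_1\}.
\]
If it fails for the first time at $n$, then $n\ge2n_1$ and $\Tk_n$ occurs. By Lemma \ref{lem:transition}, $\PP_y(A)\ge\frac12$ once $m$ is large, uniformly in $y$.

Let $k\ge1/\delta$ be large and $n\ge\max\{n_1,k\}$. Suppose that $A$ holds and that $\xi\circ\sigma^{iL}<\delta$ for $n-k\le i<n$. Let $j\le n$ be minimal with $\Xi_n-\Xi_{n-j}>\delta j$. Then $j>k$ and $\sigma^{(n-j)L}\om\in\Tk_j$. So this situation has probability at most $\sum_{j>k}e^{-cj}$. It follows that any limit $\mu$ in \eqref{eq:limits}, with $\mu_n=\PP_y(\,\cdot\mid A)$, gives mass $O(e^{-ck})$ to the open set $\{\xi\circ\sigma^{iL}<\delta\text{ for all }i<k\}$. Letting $k\to\infty$, we see that almost all ergodic components of $\mu$ have $\int\xi>0$. By Jensen's inequality,
\[
\frac1n\log\frac{M_{nL}(y)}{\PP_y(A)}\ge\frac1n\sum_{i<n}\EE_y\bigl(\varphi\circ\sigma^{iL}\,\big|\,A\bigr).
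\]
By Lemma \ref{lem:regimes} and lower semicontinuity, the lower limit of the right-hand side is at least $-(\alpha_*+\e)L\chi$. As $M_n(y)$ is nonincreasing in $n$, \eqref{eq:growth} follows.

If $\lam>g$, a stationary measure with $\int\xi=0$ would be carried by $\Uk=\{0^\infty,1^\infty\}$, by \eqref{eq:defects}. This is impossible, since $\Pi\om\in I[\eta]$. So the last step applies, without conditioning, to every $y\in I[\eta]$. Every interior point has a descendant there.
\end{proof}

\section{Proof of Theorem \ref{thm:biased}}

Part (ii) follows from Theorem \ref{thm:known} and \eqref{eq:offE}. The final assertion follows from \eqref{eq:onE} on $E$, and from \eqref{eq:offE} and Theorem \ref{thm:known}(i) off $E$. Parts (i) and (iii) share a common scheme, which we describe first.

\subsection{Three lemmas on scales}

Intervals of scales $(k,n]$ are understood to consist of integers.

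\begin{lemma}\label{lem:exhaust}
Given $c,\e>0$, there is $\delta>0$ with the following property. Suppose that every interval in $(0,N]$ of length at least $\delta N$ contains a marked interval of relative length at least $c$. Then all but $\e N$ points of $(0,N]$ are covered by disjoint marked intervals of length at least $c\delta N$.
\end{lemma}

\begin{proof}
Choose $j$ with $(1-c)^j<\e/2$, and let $\delta=2^{-j-1}\e$. In each of $j$ rounds, remove a marked interval from every remaining interval of length at least $\delta N$. The intervals that become too short have total length at most $2^j\delta N$, and the others at most $(1-c)^jN$.
\end{proof}

Let $\Dk_n$ be the partition of $\R$ into the intervals $[j\lam^n,(j+1)\lam^n)$, and let $Q_n(x)$ be the one containing $x$. A \textit{$\theta$-selection}, $\theta\ge0$, assigns to each $k<n$ and $Q\in\Dk_k$ a family $\Fk(Q,n)\subset\Dk_n$, with
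\[
\#\Fk(Q,n)\le e^{\theta(n-k)+o(n)}
\]
uniformly. We then call $(k,n]$ \textit{cheap} for $x$ if $Q_n(x)\in\Fk(Q_k(x),n)$.

\begin{lemma}\label{lem:cheap}
Fix a $\theta$-selection and $c>0$.

{\bf (i)} Let $F\subset I$. Suppose that for all $x\in F$ and $\delta>0$, and all $N\ge N(x,\delta)$, every interval in $(0,N]$ of length at least $\delta N$ contains an interval of relative length at least $c$ which is cheap for $x$. Then $\dim_HF\le\theta/\chi$.

{\bf (ii)} If a probability measure $\mu$ on $I$ has exact dimension $d>\theta/\chi$, then $\mu$-almost every $x$ has only finitely many cheap intervals $(k,n]$ with $n-k\ge cn$.
\end{lemma}

\begin{proof}
(i) Apply Lemma \ref{lem:exhaust} to the cheap intervals. The resulting collection has bounded size, so there are polynomially many possibilities for it. For each of them, counting from coarse to fine scales leaves at most $e^{(\theta+\e\chi)N+o(N)}$ possibilities for $Q_N(x)$. Hence $\dim_HF\le\theta/\chi+\e$.

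(ii) For almost every $x$ and large $n$, we have $e^{-\e n}\le\lam^{-dk}\mu(Q_k(x))\le e^{\e n}$ for all $k\le n$. The points satisfying this for which $(k,n]$ is cheap have measure at most $e^{(\theta-d\chi)(n-k)+2\e n+o(n)}$. Take $\e$ small and apply Borel--Cantelli.
\end{proof}

The third lemma turns an estimate valid for most words into a statement about all words. Let $D_m(\lam)$ be the dyadic interval of length $2^{-m}$ containing $\lam$, and let $\Omega^R$ be the set of concatenations of $R$ words from $\Omega$.

\begin{lemma}\label{lem:iterate}
Fix $p$, an integer $R\ge2$, $\zeta>0$, and an interval $J'\subset(\frac12,1)$. Suppose that to each $\lam\in J'$ and $\Omega\subset\{0,1\}^\ell$ there corresponds a set $\Gamma_\lam(\Omega)\subset\Omega^R$, depending on $\lam$ only through $D_{R\ell}(\lam)$. Suppose that for large $\ell$, all $\Omega$, and all dyadic intervals $D$ of length $2^{-\ell}$,
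\begin{equation}\label{eq:gain}
\int_{D\cap J'}p(\Gamma_\lam(\Omega))\,d\lam\le|D|\,e^{-2\zeta R\ell}p(\Omega)^R.
\end{equation}
Let $k>|\log p|/\zeta$, and let $\Omega_\ell\subset\{0,1\}^\ell$ be given for each $\ell$. Then for almost every $\lam\in J'$ the iterate $\Gamma_\lam^k(\Omega_\ell)$ is empty for all large $\ell$.
\end{lemma}

\begin{proof}
The $j$-th iterate depends only on $D_{R^j\ell}(\lam)$. By \eqref{eq:gain} and Markov's inequality, outside a set of parameters of measure at most $ke^{-\zeta\ell}$, the quantity $(R^j\ell)^{-1}\log p(\Gamma^j_\lam(\Omega_\ell))$ drops by at least $\zeta$ at each of the first $k$ steps. It is initially at most $0$, and it is at least $\log p$ for a nonempty set. Apply Borel--Cantelli.
\end{proof}

\subsection{Large local dimensions}

If $\lam>g$, both sides of \eqref{eq:large} vanish, by \eqref{eq:offE}. So let $J\subset(\frac12,g)$. The shift $\Uk$ is the set of paths in a graph whose vertices are the safe words. Its \textit{components} are the subshifts carried by the strongly connected components of this graph. Let
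\begin{equation}\label{eq:G}
G(q)=\max\{h_\mu(\sigma):\ \mu\text{ is invariant, carried by one component},\ \mu[0]=q\},
\end{equation}
with $G(q)=0$ if there is no such measure. The conditional variational principle \cite{FFW} states that, in a mixing shift of finite type, the set where a Birkhoff average converges to $q$ has entropy equal to the largest entropy of an invariant measure with mean $q$. It extends to irreducible shifts by passing to a power of $\sigma$. Every sequence in $\Uk$ eventually stays in one component, so the right-hand side of \eqref{eq:large} equals $G(q)/\chi$.

\begin{lemma}\label{lem:symmetric}
Every infinite component $Y$ satisfies $\ov Y=Y$, where the bar denotes reflection.
\end{lemma}

\begin{proof}
Take $w0\om,\,w1\om'\in Y$ with $|w|\ge\ell_0$. The points $\Pi(0\om)$ and $\Pi(1\om')$ lie on opposite sides of $C_\lam$, whose center is that of $I$. So the reflection $\om''\in\ov Y$ of one of $0\om,1\om'$ projects between them. For each nonempty suffix $w'$ of $w$, the point $\Pi(w'\om'')$ then lies between two points on the same side of $C_\lam$. Hence $w\om''\in\Uk$, and there is a path from $Y$ to $\ov Y$. Its reflection is a path back.
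\end{proof}

\begin{lemma}\label{lem:porous}
For almost every $\lam\in J$ there is $c>0$ such that, for all large $n$ and all $x\in E$, every word in $W_n(x)$ has a subword of length at least $cn$ which occurs in a component of $\Uk$.
\end{lemma}

\begin{proof}
Let $\Gamma_\lam(\Omega)$ consist of those $u\in\Omega^R$ for which
\[
\Pi_{\lam'}(\sigma^{i-1}\om)=\Pi_{\lam'}(\ov u_i\om')
\]
for some $\lam'\in D_{R\ell}(\lam)\cap J$, $i\le\ell$, $\om\in[u]$ and $\om'\in Z_{R\ell}(\delta)$. Given $u$, $i$ and $\om'|R\ell$, (F3) confines $\lam$ to an interval of length $C\lam_+^{(R-1)\ell}$. By \eqref{eq:count}, a given $u$ belongs to $\Gamma_\lam(\Omega)$ for a set of parameters of measure at most $C\ell e^{(h_*+o_\delta(1))R\ell}\lam_+^{(R-1)\ell}$. Since $h_*<-\log\lam_+$, we can choose $\delta$, $R$ and $\zeta$ so that \eqref{eq:gain} holds. Apply Lemma \ref{lem:iterate} with $p=\frac12$ and $\Omega_\ell=\{0,1\}^\ell$.

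Let $\om$ be an expansion of $x\in E$, and let $\ell=\lfloor n/R^k\rfloor$. Suppose that each of the first $R^k$ blocks of length $\ell$ contains a position $i$ with $\Pi(\sigma^{i-1}\om)\in C_\lam$. The other child at such a position lies in $E$, to which \eqref{eq:EK} applies. By induction on $j\le k$, the consecutive blocks of $\om|R^k\ell$ of length $R^j\ell$ belong to $\Gamma_\lam^j(\Omega_\ell)$. For $j=k$ this is a contradiction.

So some block contains no such position. By Lemma \ref{lem:safe}(ii) it is a path in the graph, and it spends a fixed proportion of its length in one component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:biased}(iii)]
By \eqref{eq:offE}, the level set of $\alpha(q)$ is contained in $E$. Let $z_n(x)$ be the least number of zeros in a word of $W_n(x)$. By \eqref{eq:uniform} and \eqref{eq:onE}, a point $x\in E$ belongs to the level set if and only if $z_n(x)/n\to q$. This gives the lower bound in \eqref{eq:large}, as in \cite{JSS}.

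For the upper bound, let $\partial(v)$ be the absolute difference between the numbers of zeros and ones in $v$, and let $r=|2q-1|$. Let $\Gk_m$ be the set of words $v$ of length $m$ which occur in a component and satisfy $\partial(v)\ge(r-2\e)m$. We claim that
\begin{equation}\label{eq:Gcount}
\limsup_{m\to\infty}\frac1m\log\#\Gk_m\le G(q)+o_\e(1).
\end{equation}
Indeed, by the usual empirical measure argument and upper semicontinuity of entropy, the limit of the left-hand side as $\e\to0$ is either $-\infty$ or at most $h_\mu(\sigma)$, for an invariant measure $\mu$ on a component with $|2\mu[0]-1|\ge r$. If $h_\mu(\sigma)>0$, Lemma \ref{lem:symmetric} lets us mix $\mu$ with its reflection so as to obtain $\mu[0]=q$, without changing the entropy.

For $Q\in\Dk_k$, let $\Fk(Q,n)$ consist of the intervals in $\Dk_n$ that meet $S_{uv}I$ for some $v\in\Gk_{n-k}$ and some $u\in\bigcup_{x\in E\cap Q}W_k(x)$. By \eqref{eq:nomiss}, points of $E$ closer than $\kappa'\lam^k$ have the same set $W_k$. So \eqref{eq:uniform} and \eqref{eq:Gcount} show that this is a $\theta$-selection with $\theta=G(q)+o_\e(1)$.

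Let $x$ be in the level set, and let $(k,n]\subset(0,N]$ have length at least $\delta N$. If $q\le\frac12$, a word attaining $z_n(x)$ has at most $z_n(x)-z_k(x)$ zeros in $(k,n]$. If $q\ge\frac12$, any extension in $W_n(x)$ of a word attaining $z_k(x)$ has at least that many. In either case, for large $N$, some word of $W_n(x)$ has a block $v$ on $(k,n]$ with $\partial(v)\ge(r-\e)|v|$. By Lemmas \ref{lem:porous} and \ref{lem:exhaust}, all but $\e|v|$ letters of $v$ are covered by disjoint subwords of length at least $c_\e|v|$, each occurring in a component. Since $\partial$ is subadditive, one of them belongs to $\bigcup_m\Gk_m$, and it occupies a cheap interval. Lemma \ref{lem:cheap}(i) gives $f_{\lam,p}(\alpha(q))\le\theta/\chi$. Let $\e\to0$.
\end{proof}

\subsection{Small local dimensions}

By Theorem \ref{thm:known}, it remains to prove (i) when $h(p)>\chi$, so that $\alpha_*=1$.

Let $\gamma(t)=(t^i/i!)_{0\le i<R}$ and $0<s<1$. We use \cite[Theorem 2.1]{GGW} in the following case. For each $t$ in a $\delta$-net of $[-1,1]$, take some boxes from a tiling of $\R^R$ by $\delta\times1\times\dots\times1$ boxes with short side parallel to $\gamma(t)$. Let $\mu$ be a measure on the unit ball with $\mu(B(v,r))\le Ar^s$ for all $v,r$. If every point of its support lies in at least $\delta^{\epsilon-1}$ of the boxes, then their total number is at least $c(R,s,\epsilon)A^{-1}\mu(\R^R)\delta^{-1-s+C(R)\sqrt\epsilon}$.

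\begin{lemma}\label{lem:GGW}
Given $R\ge2$, $s\in[0,1)$, $\e>0$ and a bounded set in $\R^R$, there is $\zeta>0$ such that the following holds for small $\delta$. If a probability measure $\mu$ on this set satisfies $\mu(B(v,r))\le\delta^{-\e}r^s$ for all $v$ and all $r\ge\delta$, then
\[
\int_0^1\mu\bigl\{v:\ \mu\{v':|\gamma(t)\cdot(v-v')|\le4\delta\}>\delta^{s-2\e}\bigr\}\,dt\le\delta^\zeta.
\]
\end{lemma}

\begin{proof}
The case $s=0$ is trivial, and rescaling into the unit ball affects only constants. For each $t$ in the net, take the boxes that come within $\delta$ of a point $v$ counted by the integrand at a parameter within $2\delta$ of $t$. Each lies in a slab of width $O(\delta)$ and mass at least $\delta^{s-2\e}$, so there are $O(\delta^{2\e-s-1})$ boxes in all. Let $\mu'$ be $\mu$ averaged over translations of size at most $\delta$. It satisfies the Frostman condition at all scales, with $A=C\delta^{-\e}$. By the quoted theorem, the points lying in at least $\delta^{2\zeta-1}$ boxes have $\mu'$-measure $O(\delta^{\e-C\sqrt\zeta})$. The integral is therefore $O(\delta^{2\zeta}+\delta^{\e-C\sqrt\zeta})$, which suffices if $\zeta$ is small.
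\end{proof}

Write $X_u(\lam)=\sum_iu_i\lam^i$. Given $0<a<\chi$, call a word $u$ \textit{heavy} if $p_u\ge e^{-a|u|}$.

\begin{lemma}\label{lem:light}
For almost every $\lam\in(\frac12,1)$, and all $p$, $0<a<\chi$ and $\e>0$, one can designate certain words as \emph{light}, and find $c,C>0$, so that:

{\bf (i)} for all $m$ and $x$, the light words $u$ of length $m$ with $|X_u(\lam)-x|\le\lam^m$ have total weight at most $Ce^{-(a-\e)m}$;

{\bf (ii)} every sufficiently long word $u$ has a heavy or light subword of length at least $c|u|$.
\end{lemma}

\begin{proof}
A small change of $p$ changes $|u|^{-1}\log p_u$ by a uniformly small amount, which can be absorbed by decreasing $a$ and $\e$. So we may fix rational $p,a,\e$, and a compact interval $J'\subset(\frac12,e^{-a})$ of parameters.

Let $\Omega\subset\{0,1\}^\ell$ and $m=R\ell$. If $\Omega$ is empty or contains a heavy word, put $\Gamma_\lam(\Omega)=\varnothing$. Otherwise let $\Gamma_\lam(\Omega)$ consist of those $u\in\Omega^R$ such that, for some $\lam'\in D_m(\lam)$,
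\[
p\{v\in\Omega^R:\ |X_u(\lam')-X_v(\lam')|\le2(\lam')^m\}>e^{-(a-\e)m}.
\]
We verify \eqref{eq:gain} for large $R$. Let $\lam_0$ be the left endpoint of $D$, let $\delta=\lam_0^m$, and set
\[
V_u=\bigl(2^{-i\ell}X_u^{(i)}(\lam_0)\bigr)_{0\le i<R}.
\]
If $\lam=\lam_0+2^{-\ell}t\in D$ and $\lam'\in D_m(\lam)$, then $(\lam')^m=(1+o(1))\delta$ and
\begin{equation}\label{eq:taylor}
X_u(\lam')=\gamma(t)\cdot V_u+O(2^{-m})=\gamma(t)\cdot V_u+o(\delta).
\end{equation}

The series $\psi$ in (F3) form a compact family of nonzero analytic functions on the unit disc. Hence there is $k_0$ such that $\sum_{i\le k_0}|\psi^{(i)}|\ge c$ on a neighborhood of $J'$, for all $\psi$. Let $R>k_0$. If $u,v$ first differ at position $j$, then $\pm\lam^{-j}(X_u-X_v)$ is such a series, and Leibniz's rule gives, for large $\ell$,
\[
|V_u-V_v|\ge cm^{-k_0}2^{-k_0\ell}\lam_0^j\ge2^{-(k_0+1)\ell}\lam_0^j.
\]
So the words $u$ with $V_u$ in a given ball of radius $r\ge\delta$ share their first $i$ blocks of length $\ell$, for some $i$ with $\lam_0^{i\ell}\le2^{(k_0+3)\ell}r$.

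Define $s_*\in[0,1)$ by $\lam_0^{s_*\ell}=\min\{1,e^{-a\ell}/p(\Omega)\}$, and round it down to a multiple $s$ of $\e/3$. Every word of $\Omega$ has normalized weight at most $\lam_0^{s\ell}$. Thus the law $\mu$ of $V_u$, for the normalized weights on $\Omega^R$, satisfies
\[
\mu(B(v,r))\le2^{(k_0+3)\ell}r^s\le\delta^{-\e/3}r^s\qquad(r\ge\delta),
\]
provided $R$ is large. Moreover, $p(\Omega)^R\delta^{s-2\e/3}\le e^{-am}\delta^{-\e}\le e^{-(a-\e)m}$. There are finitely many possible $s$, so \eqref{eq:taylor} and Lemma \ref{lem:GGW}, with $\e/3$ in place of $\e$, give \eqref{eq:gain}.

Apply Lemma \ref{lem:iterate} to the sets $\Omega_\ell$ of all words of length $\ell$ that are not heavy. No iterate contains a heavy word. Call a word light if it belongs to $(\Gamma_\lam^j(\Omega_\ell))^R\setminus\Gamma_\lam^{j+1}(\Omega_\ell)$ for some $\ell$ and some $j<k$. At most $k$ of these sets consist of words of a given length, so (i) holds with $C=k$. For large $\ell$, a word of length $R^k\ell$ with no heavy or light subword of length at least $\ell$ would belong to the empty set $\Gamma_\lam^k(\Omega_\ell)$. This proves (ii).
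\end{proof}

For $Q\in\Dk_n$ let $\widetilde W(Q)=\{u\in\{0,1\}^n:\dist(Q,S_uI)\le|I|\lam^n\}$, and let $\widetilde M_n(x)=p(\widetilde W(Q_n(x)))$. Since $\lam(|I|+1)=|I|$, the prefix of length $k$ of a word in $\widetilde W(Q_n(x))$ belongs to $\widetilde W(Q_k(x))$. Also,
\begin{equation}\label{eq:Mtilde}
\nula^p(B(x,\lam^n))\le\widetilde M_n(x)\le\nula^p(B(x,C\lam^n)).
\end{equation}

\begin{lemma}\label{lem:selection}
Let $\lam$ satisfy Lemma \ref{lem:light}, let $h(p)>\chi$, and suppose $q'>0$ and $0<\alpha'<\alpha(q')<1$. There are an $h(q')$-selection and $c>0$ with the following property. If $x\in I$, $n-k$ is large, and $\widetilde M_n(x)\ge\lam^{\alpha'(n-k)}\widetilde M_k(x)$, then $(k,n]$ contains an interval of length at least $c(n-k)$ which is cheap for $x$.
\end{lemma}

\begin{proof}
Let $a=\chi\alpha(q')$, and choose $\e>0$ small enough that $(a-2\e)(1-\e)>\alpha'\chi$. Heavy words are those whose proportion of zeros is at most $q'$. As $\alpha(p)=h(p)/\chi>1$, we have $q'<p$, and Chernoff's bound gives
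\begin{equation}\label{eq:chernoff}
p\{u\in\{0,1\}^m:\ u\text{ is heavy}\}\le e^{(h(q')-a)m}.
\end{equation}

A \textit{pattern} is a division of an initial interval of $\N$ into pieces labeled heavy, light or free. A word follows the pattern if its blocks on the heavy and light pieces are heavy and light, respectively. For a division point $t$ and $Q\in\Dk_t$, let $m(Q)$ be the weight of the words in $\widetilde W(Q)$ that follow the pattern up to $t$.

By Lemmas \ref{lem:light}(ii) and \ref{lem:exhaust}, every word of length $n$ follows a pattern with at most $C_0$ pieces, in which $(0,k]$ is free, the other free pieces have total length at most $\e(n-k)$, and each remaining piece has length at least $c(n-k)$. Here $C_0$ and $c$ do not depend on $k,n$. For one of these patterns,
\begin{equation}\label{eq:pattern}
m(Q_n(x))\ge(n-k)^{-C}\widetilde M_n(x)\ge(n-k)^{-C}\lam^{\alpha'(n-k)}m(Q_k(x)).
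\end{equation}
Across a free piece, $m(Q_t(x))$ does not increase. Across a light piece $(t,t']$ it is multiplied by at most $e^{-(a-2\e)(t'-t)}$, by Lemma \ref{lem:light}(i). So \eqref{eq:pattern} and the choice of $\e$ give a heavy piece $(t,t']$ such that $Q=Q_t(x)$ and $Q'=Q_{t'}(x)$ satisfy
\begin{equation}\label{eq:ratio}
m(Q')\ge e^{-a(t'-t)}m(Q)>0.
\end{equation}

For arbitrary $t<t'$ and $Q\in\Dk_t$, let $\Fk(Q,t')$ consist of the intervals $Q'\in\Dk_{t'}$ that meet $Q$ and satisfy \eqref{eq:ratio} for some pattern with at most $C_0$ pieces, ending with the heavy piece $(t,t']$. For each such pattern, \eqref{eq:chernoff} gives
\[
\sum_{Q'\cap Q\ne\varnothing}m(Q')\le Ce^{(h(q')-a)(t'-t)}m(Q),
\]
so at most $Ce^{h(q')(t'-t)}$ intervals satisfy \eqref{eq:ratio}. The number of patterns is polynomial in $t'$, so this is an $h(q')$-selection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:biased}(i)]
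Let $h(p)>\chi$ and $\alpha(q)<1$. Choose $q'>q$ and $\alpha'$ with $\alpha(q)<\alpha'<\alpha(q')<1$. If $d(\nula^p,x)=\alpha(q)$, then $\widetilde M_n(x)=\lam^{\alpha(q)n+o(n)}$ by \eqref{eq:Mtilde}. Hence, for large $N$, Lemma \ref{lem:selection} applies to all intervals in $(0,N]$ of length at least $\delta N$. Lemma \ref{lem:cheap}(i) gives $f_{\lam,p}(\alpha(q))\le h(q')/\chi$. Let $q'\searrow q$.

For the lower bound we may assume $q>0$. Since $h(q)\le\chi\alpha(q)<\chi$, the measure $\nula^q$ has exact dimension $h(q)/\chi$, by (F2). Let $0<q'<q$ and $0<\alpha'<\alpha(q')$. Lemma \ref{lem:selection} with $k=0$ and Lemma \ref{lem:cheap}(ii) show that, for $\nula^q$-almost every $x$, we have $\widetilde M_n(x)<\lam^{\alpha'n}$ for all large $n$. Letting $q'\nearrow q$ and $\alpha'\nearrow\alpha(q)$, we get $\underline d(\nula^p,x)\ge\alpha(q)$. The law of large numbers and \eqref{eq:ss} give $\ov d(\nula^p,x)\le\alpha(q)$ almost surely. So the level set has full $\nula^q$-measure.
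\end{proof}

\section{Proof of Theorem \ref{thm:exceptions} and further questions}\label{sec:exceptions}

We construct parameters for which the conclusion of Lemma \ref{lem:porous} fails, because a family of expansions returns periodically to $C_\lam$. Periodic returns to the overlap are also used in \cite{SX} to produce points with infinitely many codings.

\begin{proof}[Proof of Theorem \ref{thm:exceptions}]
Let $k$ be large and odd, and let $N=4k$. Let $V$ be the set of words of length $N-3$ which begin with $0$, end with $1$, and have no run of more than $k-3$ equal digits. Then $\#V\ge2^{N-6}$. Put $v_1=10^k1(01)^{(3k-5)/2}$, and choose $v_2,v_3,\ldots\in V$ arbitrarily. For $e\in\{0,1\}^\N$ define
\[
\mathbf a(e)=(01^{N-4}\,0e_11)(01^{N-4}\,0e_21)\ldots,\qquad \mathbf b(e)=(v_1\,0e_11)(v_2\,0e_21)\ldots.
\]
The difference $\Pi_\lam\mathbf b(e)-\Pi_\lam\mathbf a(e)$ does not depend on $e$. It is positive at $\lam=\frac12$ and negative at $\lam=0.55$. Choose a zero $\lam$ in between. Then $|I|-1=\Pi(\sigma\mathbf b)+(|I|-\Pi(\sigma\mathbf a))$, whence
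\begin{equation}\label{eq:hole}
\lam^{k+1}\le|I|-1\le2.5\,\lam^k.
\end{equation}

If a digit $1$ is followed by at most $k-3$ consecutive zeros, the sequence after it has value at least $\lam^{k-2}>3\lam^k$. By \eqref{eq:hole}, choosing the digit $0$ instead leads to a point at distance at least $\lam^k/2$ from $I$. The same holds with the digits interchanged. This applies to every digit of $\mathbf a(e)$ except the first of each block, and to every digit of $\mathbf b(e)$ except the very first. So the expansions of $x=\Pi\mathbf a(e)$ are $\mathbf a(e)$ and the sequences $(\mathbf a(e)|jN)\,\mathbf b(\sigma^je)$, $j\ge0$. Moreover, the inequalities \eqref{eq:onE} hold at $x$ with $\kappa'=\lam^k/2$.

Suppose $\freq_0(e)=\frac12$. Then $\freq_0(\mathbf a(e))=q:=5/(8k)$, while any $k$ consecutive digits of $\mathbf b(\sigma^je)$ include a zero. Hence $d(\nula^p,x)=\alpha(q)$ for all $p<\frac12$, and these points form a set of positive dimension. For $p$ close to $\frac12$ we have $\alpha(q)>1=\alpha_*$. However, by \eqref{eq:hole} a unique expansion cannot contain $01^{k+2}$. Since $0<q<1/(k+2)$, the set on the right of \eqref{eq:large} is empty, and \eqref{eq:large} fails.

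Finally, let $(v_j)$ and $(v'_j)$ first differ at index $j$, and let $\lam,\lam'$ be the chosen zeros. Take the same $e$ for both. At the first digit where $\mathbf b$ and $\mathbf b'$ differ, their tails project under $\Pi_\lam$ to opposite sides of $C_\lam$. Thus $|\Pi_\lam\mathbf b-\Pi_\lam\mathbf b'|\ge c_k2^{-jN}$. As $\Pi_\lam\mathbf b=\Pi_\lam\mathbf a$ and $\Pi_{\lam'}\mathbf b'=\Pi_{\lam'}\mathbf a$, and all these series are uniformly Lipschitz on $[0,0.55]$, we get $|\lam-\lam'|\ge c'_k2^{-jN}$. So the chosen zeros form a set of dimension at least $\log\#V/(N\log2)\ge1-6/N$. Let $k\to\infty$.
\end{proof}

Our proofs do not identify any explicit parameter for which Theorems \ref{thm:unbiased} and \ref{thm:biased} hold. They also leave open whether, for almost every $\lam$, each point of $E_\lam$ has only finitely many expansions, and whether the density of $\nula$ is locally bounded away from zero on $I_\lam\setminus E_\lam$.

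\end{document}
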